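\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}} \def\Z{\mathbb{Z}} \def\N{\mathbb{N}} \def\T{\mathbb{T}}
\def\S{\mathbb{S}} \def\P{\mathbb{P}} \def\E{\mathbb{E}}
\def\Dc{\mathcal{D}} \def\Gc{\mathcal{G}} \def\Kc{\mathcal{K}}
\def\Nc{\mathcal{N}} \def\Oc{\mathcal{O}} \def\Rc{\mathcal{R}}
\def\dd{\mathrm{d}} \def\eps{\varepsilon} \def\lc{\mathrm{lc}}

\title{Planar diffusions with measurable coefficients:\\
a non--uniqueness and universality result}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that uniqueness in law fails for the planar equation
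$\dd X_t=a^{1/2}(t,X_t)\dd W_t$ with $a$ Borel, bounded and uniformly elliptic.
This is the case left between the classical uniqueness theorems (dimension one,
or dimension two without time dependence) and Nadirashvili's counterexample in
dimension three. We prove more. In every dimension $d\ge2$ there is a single
coefficient whose solutions approximate, to a prescribed accuracy, all It\^o
martingales with given ellipticity bounds. Its Fokker--Planck equation has
infinitely many solutions with the same initial value, even among densities
bounded above and below. The proof regularizes all measure--valued controls at
once, and then realizes them with one coefficient by fast switching in time and
in space.
\end{abstract}

\section{Introduction}

This paper concerns uniqueness in law for the equation
\begin{equation}\label{eq:sde}
 \dd X_t=a^{1/2}(t,X_t)\,\dd W_t\quad\text{in }\R^d,
 \qquad \Lambda^{-1}I\le a\le\Lambda I,
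\end{equation}
when the symmetric matrix $a$ is only Borel measurable. We answer the question
for $d=2$, in the negative.

\medskip
Here is an informal version of the result (see Section \ref{sec:main} for the
statements). Next to \eqref{eq:sde}, consider the controlled processes
\begin{equation}\label{eq:ctrl}
 \dd Y_t=\alpha_t^{1/2}\,\dd W_t,\qquad L^{-1}I\le\alpha_t\le LI,
\end{equation}
where $\alpha$ is any progressively measurable process. The mimicking theorem
of Gy\"ongy \cite{Gy} attaches to each $Y$ a coefficient $a$ for which
\eqref{eq:sde} has a solution with the same one--dimensional marginals. We show
that, when $d\ge2$ and agreement is required only on a grid of times,
\emph{one coefficient serves for all $Y$}. The agreement holds for the joint
law at the grid times, and it is exact modulo $\Z^d$. The constant $\Lambda$
depends on $d$ and $L$ but not on the grid. So the solutions of one
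uncontrolled equation can imitate a whole control system.

\medskip
Weak solutions of \eqref{eq:sde} exist from every starting point, by a theorem
of Krylov \cite[Chapter 2, Section 6]{KrB}. Stroock and Varadhan
\cite[Chapter 7]{SV} proved uniqueness when $a$ is continuous in $x$, uniformly
in $t$. Certain discontinuities are allowed by Bass and Pardoux \cite{BP} and
by Krylov \cite{Kr04}. With no regularity at all, uniqueness holds if $d=1$,
and if $d=2$ and $a$ does not depend on time (Krylov \cite{Kr69}; see
\cite[Exercises 7.3.3 and 7.3.4]{SV}). For $d\ge3$ it fails, by the example of
Nadirashvili \cite{Na}, which was simplified by Safonov \cite{Sa}. These two
papers are the closest to ours, and the idea of obtaining non--uniqueness from
homogenization on infinitely many scales is theirs. Their examples have three
diffusing coordinates, so none of the coordinates can be read as time. To the
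best of our knowledge, the planar time--dependent case has remained undecided.

There is a weaker form of the question, in which uniqueness is asked only among
solutions of the Fokker--Planck equation with bounded densities. Positive
answers were given by Figalli \cite{Fi} and Trevisan \cite{Tr} under
assumptions on weak derivatives of $a$, and by Belaribi and Russo \cite{BR}
when $a$ is a measurable multiple of the identity. We show that uniform
ellipticity does not give this form of uniqueness either. The failure occurs
for $d\ge2$, and for the stationary equation in dimension at least three. As
far as we know, this statement and the universality described above are new in
every dimension.

\medskip
Our starting point is the method by which Djete \cite{Dj} obtained the limit
theory of extended mean field control. He describes a control through the joint
law of state and action, constrained only by a Fokker--Planck equation.
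Following \cite{Gy}, he convolves this law with a kernel and divides by the
convolved marginal, which gives a smooth equation that is still elliptic. He
then realizes the averaged coefficients by fast switching in time. In \cite{Dj}
the method is a way around the possible lack of uniqueness, and each relaxed
control gets its own approximating sequence. We use it to produce
non--uniqueness. With a kernel that shrinks at both ends of the time interval,
the regularization makes the \emph{whole} set of relaxed controls uniformly
smooth and keeps their end points. We then switch in space as well as in time,
so that all the regularized equations are driven to the same coefficient.

The switching is organized by convex integration. Wave cones go back to Tartar
\cite{Ta}, and we use lamination hulls and localized plane waves in the manner
of M\"uller and \v Sver\'ak \cite{MS} and De Lellis and Sz\'ekelyhidi
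\cite{DS}. The coefficient of a linear equation is treated as an unknown of
such a scheme in \cite{AFS} and \cite{CGSW}. What is specific to our problem is
the cycle of splittings in Section \ref{ss:split}. It contracts the
disagreement between the coefficients while ellipticity and densities stay
bounded, and it does so for arbitrarily many equations at once.

\medskip
Section \ref{sec:form} sets up the uncontrolled equation, the controlled
processes and their measure--valued description. Section \ref{sec:main} states
the results. Section \ref{sec:proofs} derives them from two propositions on
Fokker--Planck equations, which are proved in Section \ref{sec:approx}.

\medskip
{\bf\large Notations}. $(i)$ Throughout, $d\ge2$. We write $\S$ for the
symmetric $d\times d$ matrices, $\S^+$ for the positive definite ones, and
$\S_\Lambda:=\{A\in\S:\Lambda^{-1}I\le A\le\Lambda I\}$ for $\Lambda\ge1$. We
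put $A:B:=\mathrm{Tr}(AB)$. The Hessian in $x$ is $D^2$, and
$D^2:N:=\sum_{i,j}\partial_i\partial_jN_{ij}$.

\noindent $(ii)$ The class of $x\in\R^d$ in $\T^d:=\R^d/\Z^d$ is $[x]$.
Functions on $\T^d$ are identified with periodic functions on $\R^d$. We write
$\langle f,\mu\rangle:=\int f\,\dd\mu$.

\noindent $(iii)$ Given $\tau>0$, we put $Q:=(0,\tau)\times\T^d$ and
$\overline Q:=[0,\tau]\times\T^d$. The Lebesgue measure of $B\subset Q$ is
$|B|$.

\section{Diffusions with measurable coefficients}\label{sec:form}

Fix a time step $\tau>0$ and a constant $L\ge1$.

\subsection{The uncontrolled equation}

A \emph{$(\Lambda,\tau)$--coefficient} is a Borel map
$a:[0,\infty)\times\R^d\to\S_\Lambda$ that is $\tau$--periodic in $t$ and
$\Z^d$--periodic in $x$. We identify a weak solution of \eqref{eq:sde}, started
at time $s$, with its law on continuous paths. These laws are the solutions of
the martingale problem: for each $f\in C_c^\infty(\R^d)$, the process
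$f(X_t)-\frac12\int_s^ta(r,X_r):D^2f(X_r)\,\dd r$ is a martingale.

A solution of the Fokker--Planck equation of $a$ is a family
$(\nu_t)_{t\in[0,\tau]}$ of probability measures on $\T^d$ such that
\begin{equation}\label{eq:fp}
 \langle f,\nu_t\rangle=\langle f,\nu_0\rangle
 +\frac12\int_0^t\langle a(s,\cdot):D^2f,\nu_s\rangle\,\dd s,
 \qquad f\in C^2(\T^d),\ t\in[0,\tau].
\end{equation}

\subsection{Controlled processes and measure--valued rules}

An \emph{$L$--controlled process} is a process
$Y_t=Y_0+\int_0^t\alpha_s^{1/2}\dd W_s$, $t\ge0$, on some filtered probability
space. Here $W$ is a Brownian motion of the filtration $(\mathcal F_t)$, $Y_0$
is $\mathcal F_0$--measurable, and $\alpha$ is progressively measurable with
values in $\S_L$. The next definition is the deterministic form, on the torus,
of the measure--valued rules of \cite{Dj}.

\begin{definition}
A \emph{rule} is a Borel family $m=(m_t)_{t\in[0,\tau]}$ of probability
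measures on $\T^d\times\S_L$ whose first marginals $\mu_t$ satisfy
\begin{equation}\label{eq:rule}
 \langle f,\mu_t\rangle=\langle f,\mu_0\rangle
 +\frac12\int_0^t\!\!\int A:D^2f(y)\;m_s(\dd y,\dd A)\,\dd s,
 \qquad f\in C^2(\T^d),\ t\in[0,\tau].
\end{equation}
We call $(\mu_0,\mu_\tau)$ its \emph{end points}. The set of rules is
$\Rc(L,\tau)$.
\end{definition}

By \eqref{eq:rule}, the map $t\mapsto\mu_t$ is weakly continuous.

\begin{proposition}\label{prop:cond}
Let $Y$ be $L$--controlled, let $k\in\N$, and let $\zeta$ be an
$\mathcal F_{k\tau}$--measurable variable with values in a Polish space. Almost
surely, the conditional laws of $[Y_{k\tau}]$ and $[Y_{(k+1)\tau}]$ given
$\zeta$ are the end points of a rule.
\end{proposition}

\begin{proof}
View $(Y_{k\tau+\cdot},\alpha_{k\tau+\cdot})$ as a random element of the Polish
space $C([0,\tau];\R^d)\times L^2([0,\tau];\S_L)$, and take its regular
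conditional law given $\zeta$. Let $m_t$ be the law of
$([Y_{k\tau+t}],\alpha_{k\tau+t})$ under it, using a jointly Borel version of
the evaluation map on $L^2$. By It\^o's formula, \eqref{eq:rule} holds almost
surely for all $(f,t)$ in a countable dense set. Both sides are continuous in
$(f,t)$, so it then holds for all $(f,t)$.
\end{proof}

\section{Main results}\label{sec:main}

\begin{theorem}[Common coefficient]\label{th:common}
Let $d\ge2$ and $L\ge1$. There is $\Lambda=\Lambda(d,L)\ge L$ such that, for
every $\tau>0$, some $(\Lambda,\tau)$--coefficient $a$ has the following
property. For every rule $m\in\Rc(L,\tau)$, equation \eqref{eq:fp} has a
solution $\nu$ with
\[
 \nu_0=\mu_0\qquad\text{and}\qquad\nu_\tau=\mu_\tau .
\]
If moreover $c\,\dd x\le\mu_t\le C\,\dd x$ for all $t$, this solution satisfies
$\Lambda^{-1}c\,\dd x\le\nu_t\le\Lambda C\,\dd x$ for all $t$.
\end{theorem}

\begin{theorem}[Universality]\label{th:univ}
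Let $a$ be as in Theorem \ref{th:common}. For every $L$--controlled process
$Y$, there are a weak solution $X$ of \eqref{eq:sde} on $[0,\infty)$ and a
coupling of the laws of $X$ and $Y$ under which, almost surely,
\begin{equation}\label{eq:couple}
 X_0=Y_0\qquad\text{and}\qquad [X_{k\tau}]=[Y_{k\tau}]\quad\text{for all }k\in\N .
\end{equation}
Under this coupling, for all $n\ge1$ and $\eps\in(0,1]$,
\begin{equation}\label{eq:close}
 \P\Big(X_{k\tau}=Y_{k\tau}\text{ for all }k\le n,\ \text{ and }
 \sup_{t\le n\tau}|X_t-Y_t|<\eps\Big)
 \ \ge\ 1-4dn\exp\Big(-\frac{\eps^2}{8d\Lambda\tau}\Big).
\end{equation}
\end{theorem}

Since $\Lambda$ does not depend on $\tau$, the right side of \eqref{eq:close}
tends to $1$ when $\tau\to0$ with $n\tau$ and $\eps$ fixed.

\medskip
To state the consequences for uniqueness, consider also the backward problem
\begin{equation}\label{eq:back}
 \partial_tV+\tfrac12\,a:D^2V=0\ \text{ in }Q,\qquad V(\tau,\cdot)=g .
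\end{equation}
As usual, a \emph{good solution} of \eqref{eq:back} is a uniform limit of
classical solutions of the same problem with smooth coefficients
$a_n:\overline Q\to\S_\Lambda$ that converge to $a$ almost everywhere.

\begin{corollary}[Non--uniqueness]\label{cor:non}
Let $d\ge2$, for instance $d=2$, and let $a$ be given by Theorem
\ref{th:common} with $L=2$.

$(i)$ From every $(s,x)\in[0,\infty)\times\R^d$, equation \eqref{eq:sde} has
infinitely many weak solutions with distinct laws.

$(ii)$ For every $\varphi$ of small enough norm in $C^2(\T^d)$, equation
\eqref{eq:fp} has a solution with
\[
 \nu_0=\dd x,\qquad \nu_\tau=(1+\Delta\varphi)\,\dd x,\qquad
 (2\Lambda)^{-1}\dd x\le\nu_t\le2\Lambda\,\dd x\quad\text{for all }t .
\]

$(iii)$ For every non--constant $g\in C^\infty(\T^d)$, problem \eqref{eq:back}
has infinitely many good solutions. It has no solution with $V$,
$\partial_tV$, $DV$ and $D^2V$ in $L^1(Q)$.
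\end{corollary}

\begin{remark}
$(i)$ By the uniqueness theorems recalled in the introduction, the dimension
cannot be lowered, and for $d=2$ the dependence on time cannot be removed.

$(ii)$ The constant $\Lambda$ in Corollary \ref{cor:non} cannot be close to $1$
{\rm\cite[Section 7.1]{SV}}. Ours is large, and we do not determine the
smallest possible value.

$(iii)$ Theorem \ref{th:univ} couples two laws. It does not assert that $X$ and
$Y$ are driven by the same Brownian motion.
\end{remark}

The same construction applies in the time--independent setting of
\cite{Na,Sa}, where it gives bounded densities.

\begin{theorem}[Stationary equation]\label{th:stat}
For every $n\ge3$ there is a Borel, bounded and uniformly elliptic symmetric
matrix field $\mathbf a$ on $\T^n$ such that
$\sum_{i,j}\partial_i\partial_j(\mathbf a_{ij}q)=0$ has infinitely many
linearly independent distributional solutions $q$, all lying between the same
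two positive constants.
\end{theorem}

\section{Proofs of the main results}\label{sec:proofs}

We rely here on Propositions \ref{prop:reg} and \ref{prop:merge}. Their proofs
do not use this section.

\subsection{Proof of Theorem \ref{th:common}}

Proposition \ref{prop:reg} gives a family $(\rho^m,A^m)$ indexed by all rules.
Apply Proposition \ref{prop:merge} to it, with $\Theta=\Rc(L,\tau)$, $K=2L$ and
$\Dc=\partial_t$. Extend the resulting $a$ periodically, with $a=I$ for
$t\in\tau\N$. For a rule $m$, put $q:=\rho^mu^m$. By \eqref{eq:regid} and
\eqref{eq:merge},
\begin{equation}\label{eq:weak}
 \int_Qq\,\big(\partial_t\psi+\tfrac12a:D^2\psi\big)
 =\langle\psi(\tau,\cdot),\mu_\tau\rangle-\langle\psi(0,\cdot),\mu_0\rangle,
 \qquad\psi\in C^\infty(\overline Q).
\end{equation}
Take for $\psi$ the product of a function of $t$ and of $f\in C^\infty(\T^d)$.
We find that $\int fq(t,\cdot)\,\dd x$ equals, for almost every $t$, the
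Lipschitz function
\[
 t\longmapsto\langle f,\mu_0\rangle+\frac12\int_0^t\!\!\int q\,a:D^2f\,\dd x\,\dd s,
\]
and that this function takes the value $\langle f,\mu_\tau\rangle$ at $\tau$.
Use this for $f=1$ and for a countable dense set of $f$. Since the probability
measures on $\T^d$ form a compact set, $t\mapsto q(t,x)\dd x$ has a weakly
continuous version $\nu$ on $[0,\tau]$. It solves \eqref{eq:fp} and has the
required end points. The last assertion follows from
$\Lambda^{-1}\le u^m\le\Lambda$ and Proposition \ref{prop:reg}$(iii)$. \qed

\subsection{Proof of Theorem \ref{th:univ}}

\emph{Step 1: one time step.} Let $\mathcal M$ be the set of weak solutions of
\eqref{eq:sde} on $[0,\tau]$ with a deterministic starting point. It is a Borel
set of laws, because the martingale property reduces to countably many
identities between integrals of bounded Borel functions. For $P\in\mathcal M$,
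let $\Gamma(P)$ be the pair formed by the starting point and the law of
$[X_\tau]$. By Theorem \ref{th:common} and Lemma \ref{lem:sup},
$\Gamma(\mathcal M)$ contains every $(x,\mu)$ such that $(\delta_{[x]},\mu)$
are the end points of a rule. By the Jankov--von Neumann theorem
\cite[Theorem 18.1]{Ke}, a Borel map between standard Borel spaces has a
universally measurable right inverse on its image. Let $\Sigma$ be one for
$\Gamma$.

\emph{Step 2: concatenation.} For a path $\omega$, put
$\Pi_k(\omega):=(\omega_0,[\omega_\tau],\dots,[\omega_{k\tau}])$. Start with
$X_0$ distributed as $Y_0$. Suppose that $X$ is a weak solution on $[0,k\tau]$
and that $\Pi_k(X)$ has the law of $\Pi_k(Y)$. Let $\pi(\mathbf y)$ be the
conditional law of $[Y_{(k+1)\tau}]$ given $\Pi_k(Y)=\mathbf y$. By Proposition
\ref{prop:cond}, the pair $(X_{k\tau},\pi(\Pi_k(X)))$ lies almost surely in
$\Gamma(\mathcal M)$. Its image under $\Sigma$ coincides almost surely with a
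Borel function of the path. Use this image as the conditional law of
$(X_{k\tau+t})_{t\le\tau}$ given the past. As $a$ is $\tau$--periodic, we get a
weak solution on $[0,(k+1)\tau]$, and $\Pi_{k+1}(X)$ has the law of
$\Pi_{k+1}(Y)$.

These laws are consistent and define a weak solution on $[0,\infty)$. The
sequences $(X_0,[X_\tau],[X_{2\tau}],\dots)$ and
$(Y_0,[Y_\tau],[Y_{2\tau}],\dots)$ have the same law. Gluing the laws of $X$
and $Y$ along this common marginal gives \eqref{eq:couple}.

\emph{Step 3: the estimate.} Suppose that, on each interval
$[k\tau,(k+1)\tau]$ with $k<n$, both paths stay at distance less than $\eps/2$
from their values at $k\tau$. If $X_{k\tau}=Y_{k\tau}$, then
$|X_t-Y_t|<\eps\le1$ on this interval, so the integer vector
$X_{(k+1)\tau}-Y_{(k+1)\tau}$ is zero. By induction, the event in
\eqref{eq:close} occurs. On one interval, each coordinate of either process has
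quadratic variation at most $\Lambda\tau$. By the exponential martingale
inequality, it moves by $\eps/(2\sqrt d)$ or more with probability at most
$2\exp(-\eps^2/(8d\Lambda\tau))$. Summing over the $2dn$ cases gives
\eqref{eq:close}. \qed

\subsection{Proof of Corollary \ref{cor:non}}

$(i)$ Choose $k\in\N$ with $k\tau\ge s$. Take a weak solution from $(s,x)$ up
to time $k\tau$; one exists for every Borel $\S_\Lambda$--valued coefficient
\cite[Chapter 2, Section 6]{KrB}. For $c\in[\frac12,2]$, apply Theorem
\ref{th:univ} to $Y=Y_0+\sqrt c\,W$, with $Y_0$ distributed as $X_{k\tau}$.
Attach the resulting solution at time $k\tau$, conditionally on its starting
point. This gives a weak solution from $(s,x)$ whose first coordinate satisfies
\[
 \E\cos\big(2\pi(X^1_{(k+1)\tau}-X^1_{k\tau})\big)=e^{-2\pi^2c\tau}.
\]
Different values of $c$ therefore give different laws.

$(ii)$ Put $m_t(\dd x,\dd A):=\mu_t(\dd x)\delta_{A(t,x)}(\dd A)$, where
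\[
 \mu_t:=\Big(1+\frac t\tau\Delta\varphi\Big)\dd x,\qquad
 A(t,x):=\frac{1+2\varphi(x)/\tau}{1+t\Delta\varphi(x)/\tau}\,I .
\]
Equation \eqref{eq:rule} follows by integration by parts. For small $\varphi$
we have $A\in\S_2$ and $\frac12\dd x\le\mu_t\le2\,\dd x$. Now apply Theorem
\ref{th:common}.

$(iii)$ Take $\varphi=cg$ in $(ii)$, with $|c|$ small, and let $q^c$ be the
density of the solution. Then
\begin{equation}\label{eq:gc}
 \langle g,\nu_\tau\rangle=\int g\,\dd x-c\int|Dg|^2\,\dd x .
\end{equation}
Extend $(q^c,q^ca)$ by $(1,I)$ for $t<0$. Since $\nu_0=\dd x$, the extended
pair $(q,N)$ solves $\partial_tq=\frac12D^2:N$ on $(-\infty,\tau)\times\T^d$.
Convolve it in $(t,x)$ with a nonnegative mollifier of scale $1/n$, supported
in positive times. This gives smooth solutions $(q_n,N_n)$ on $\overline Q$,
with $q_n(0,\cdot)=1$ and $q_n(\tau,x)\dd x\to\nu_\tau$ weakly. The
coefficients $a_n:=N_n/q_n$ are smooth, take values in $\S_\Lambda$, and
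converge to $a$ almost everywhere.

Let $V_n$ be the classical solution of \eqref{eq:back} with coefficient $a_n$.
The maximum principle gives $|V_n(t,\cdot)-g|\le C(\tau-t)$, with $C$
independent of $n$. The Krylov--Safonov theorem \cite{KS} bounds a H\"older
norm of $V_n$ on each set $[0,\tau']\times\T^d$, $\tau'<\tau$, in terms of $d$,
$\Lambda$, $\tau-\tau'$ and $\sup|V_n|$ only. So a subsequence converges
uniformly to a good solution $V^c$. The integral $\int V_nq_n\,\dd x$ does not
depend on time, whence $\int V^c(0,x)\,\dd x=\langle g,\nu_\tau\rangle$. By
\eqref{eq:gc}, the functions $V^c$ are distinct.

Suppose now that $V$ solves \eqref{eq:back} and has the stated integrability.
The densities $q^c$, $1$ and $1+c\Delta g$ are bounded, so \eqref{eq:weak}
extends to $\psi=V$ by density. It gives
$\langle g,\nu_\tau\rangle=\int V(0,x)\,\dd x$ for all small $c$. This
contradicts \eqref{eq:gc}. \qed

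\subsection{Proof of Theorem \ref{th:stat}}

Let $d=n-1$ and $\tau=1$, and write the points of $\T^n$ as $(t,x)$. Apply
Proposition \ref{prop:merge} with $\Dc=\frac12\partial_t^2$, $K=2$,
$\Theta=\{1,2,\dots\}$ and
\[
 \rho^\theta(t,x):=1+e^{-\theta}\cos(2\pi\theta x_1),\qquad A^\theta:=I/\rho^\theta .
\]
Put $q^\theta:=\rho^\theta u^\theta$, which lies between $(2\Lambda)^{-1}$ and
$2\Lambda$. The right side of \eqref{eq:merge} vanishes for
$\psi\in C^\infty(\T^n)$. Hence every $q^\theta$ solves the stationary equation
of the block matrix $\mathbf a:=\mathrm{diag}(1,a)$. For
$\psi=t^2\cos(2\pi jx_1)$ with $j\ge1$, the right side equals
$-\frac12e^{-\theta}\mathbf 1_{\{\theta=j\}}$. The left side is a linear
functional of $q^\theta$ that depends only on $j$. So the $q^\theta$ are
linearly independent. \qed

\section{Simultaneous approximation of Fokker--Planck equations}\label{sec:approx}

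\subsection{Ideas behind the proof}

This subsection is informal and is not used later. Take $d=2$ and diagonal
coefficients $(a_1,a_2)$, and let $\langle\cdot\rangle$ denote an average. If
the coefficient switches quickly in time, the process feels
$(\langle a_1\rangle,\langle a_2\rangle)$. This is how relaxed controls are
approximated. If it switches quickly in $x_2$, the process feels
\[
 \bar a_1=\frac{\langle a_1/a_2\rangle}{\langle1/a_2\rangle},\qquad
 \bar a_2=\frac1{\langle1/a_2\rangle}.
\]
Place thin layers, where $a_1$ is huge, in a bulk where it is tiny, with the
same $a_2$ in both. The layers determine the numerator of $\bar a_1$, and the
bulk determines the denominator. Now multiply $a_1$ by $1+\delta$ in the layers,
and the whole matrix by $1+\delta$ in the bulk. Then $\bar a_1$ is multiplied by
nearly $(1+\delta)^2$. Switching in time between this medium and its mirror
image gives the same gain in both directions.

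So two coefficients that differ by the factor $(1+\delta)^2$ can be imitated by
two that differ only by $1+\delta$. Repeating this, we expect to imitate them
by a single coefficient. Two things are needed. The repetition must not destroy
ellipticity, which is the purpose of Lemma \ref{lem:move}. And one speed of
switching must be fast enough for all rules, which is the purpose of the
regularization.

\subsection{Uniform regularization of the rules}

A family $(\rho^\theta)_{\theta\in\Theta}$ of smooth, positive, integrable
functions on $Q$ is called \emph{regular} if, on every compact subset of $Q$,
the functions $\rho^\theta$, $1/\rho^\theta$ and each derivative of
$\rho^\theta$ are bounded uniformly in $\theta$. The next result adapts the
regularization of \cite{Gy} and \cite[Section 5.2]{Dj}. Gaussian kernels with
a time--dependent variance are used for a related purpose in \cite{PRS}.

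\begin{proposition}\label{prop:reg}
One can attach to each $m\in\Rc(L,\tau)$ smooth maps $\rho^m:Q\to(0,\infty)$
and $A^m:Q\to\S_{2L}$ with the following properties.

$(i)$ The family $(\rho^m)_m$ is regular, and $(A^m)_m$ is equicontinuous on
compact subsets of $Q$.

$(ii)$ For all $\psi\in C^\infty(\overline Q)$,
\begin{equation}\label{eq:regid}
 \int_Q\rho^m\big(\partial_t\psi+\tfrac12A^m:D^2\psi\big)
 =\langle\psi(\tau,\cdot),\mu_\tau\rangle-\langle\psi(0,\cdot),\mu_0\rangle .
\end{equation}

$(iii)$ If $c\,\dd x\le\mu_t\le C\,\dd x$ for all $t$, then $c\le\rho^m\le C$.
\end{proposition}

\begin{proof}
Let $\gamma_v>0$ be the heat kernel on $\T^d$, with
$\partial_v\gamma_v=\frac12\Delta\gamma_v$. Let $\beta\in C_c^\infty((-1,1))$
be a probability density. Put $v(t):=t(\tau-t)/(4L\tau)$. On $(0,\tau)$ we have
$0<v(t)<\min(t,\tau-t)$ and $|v'|\le1/(4L)$. Define $A^m:=N^m/\rho^m$, where
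\begin{align*}
 \rho^m(t,x)&:=\int\beta(r)\int\gamma_{v(t)}(x-y)\;m_{t+rv(t)}(\dd y,\dd A)\,\dd r,\\
 N^m(t,x)&:=\int\beta(r)\int\gamma_{v(t)}(x-y)\,
 \big[(1+rv'(t))A+v'(t)I\big]\;m_{t+rv(t)}(\dd y,\dd A)\,\dd r .
\end{align*}
The eigenvalues of the matrix in brackets lie between
$\frac3{4L}-\frac1{4L}$ and $L+\frac12$. Hence $A^m\in\S_{2L}$. Each
$\rho^m(t,\cdot)$ is a probability density, $(iii)$ is clear, and
$\rho^m(t,\cdot)\ge\min\gamma_{v(t)}>0$.

Change variables to $s=t+rv(t)$. Then $\rho^m$ and $N^m$ become integrals
against $m_s(\dd y,\dd A)\dd s$ of kernels that do not depend on $m$. These
kernels are smooth in $(t,x)$. Their derivatives are bounded on compact subsets
of $Q$, uniformly in $(s,y,A)$. This proves $(i)$.

For fixed $r$, the map $t\mapsto t+rv(t)$ is a diffeomorphism of $[0,\tau]$. So
\eqref{eq:rule}, the heat equation and the chain rule give
$\partial_t\rho^m=\frac12D^2:N^m$ in $Q$. Since $v(0)=v(\tau)=0$, the measure
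$\rho^m(t,x)\dd x$ tends weakly to $\mu_0$ as $t\downarrow0$ and to $\mu_\tau$
as $t\uparrow\tau$. Integration by parts gives $(ii)$.
\end{proof}

The remainder of the section proves the following statement, which replaces a
family of coefficients by a single one.

\begin{proposition}\label{prop:merge}
For $K\ge1$ there is $\Lambda=\Lambda(d,K)\ge K$ with the following property.
Let $\tau>0$, and let $\Dc$ be $\partial_t$ or $\frac12\partial_t^2$. Let
$\Theta$ be a nonempty set, $(\rho^\theta)_{\theta\in\Theta}$ a regular family,
and $A^\theta:Q\to\S_K$ a family that is equicontinuous on compact sets. Then
there are Borel maps $a:Q\to\S_\Lambda$ and
$u^\theta:Q\to[\Lambda^{-1},\Lambda]$ such that
\begin{equation}\label{eq:merge}
 \int_Q\rho^\theta u^\theta\big(\Dc\psi+\tfrac12a:D^2\psi\big)
 =\int_Q\rho^\theta\big(\Dc\psi+\tfrac12A^\theta:D^2\psi\big),
 \qquad\theta\in\Theta,\ \psi\in C^\infty(\overline Q).
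\end{equation}
\end{proposition}

\subsection{Splitting of states}\label{ss:split}

A \emph{state} is an element $z=(a,u,U)$ of the Banach space
\[
 Z_\Theta:=\S\times\ell^\infty(\Theta)\times\ell^\infty(\Theta;\S).
\]
Here $a$ is the candidate for the common coefficient. The equation with index
$\theta$ has density $\rho^\theta u^\theta$ and coefficient
$U^\theta/u^\theta$. The \emph{defect} of $z$ is
\[
 e(z):=\sup_\theta|U^\theta-u^\theta a| .
\]
For $a\in\S^+$ and $u,s\in\ell^\infty(\Theta)$, put $[a;u,s]:=(a,u,sa)$. We
call such a state \emph{pure}, with \emph{matrix} $a$ and \emph{labels} $u,s$.
It is \emph{exact} if $u=s$. When $\Theta$ has one element, the labels are
numbers and we speak of \emph{scalar} states.

A vector $(\hat a,\hat u,\hat U)\in Z_\Theta$ is
\begin{itemize}
\item a \emph{time direction} if $\hat u=0$;
\item a \emph{space direction} if, for some unit vector $\xi\in\R^d$, we have
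$\xi\cdot\hat a\xi=0$ and $\xi\cdot\hat U^\theta\xi=0$ for all $\theta$.
\end{itemize}
A segment is \emph{admissible} if the difference of its ends is a time or a
space direction. A set is \emph{lamination convex} if it contains every
admissible segment whose ends it contains. For $E\subset Z_\Theta$, put
$E^{(0)}:=E$, and let $E^{(k+1)}$ be the union of the admissible segments with
ends in $E^{(k)}$. These sets increase. Their union $E^\lc$, the \emph{hull} of
$E$, is the smallest lamination convex set containing $E$. We use three
elementary facts.
\begin{itemize}
\item[(H1)] If $E$ is open, so are all $E^{(k)}$ and $E^\lc$, because a
translate of an admissible segment is admissible.
\item[(H2)] A lamination convex set contains every convex combination of those
of its elements that have a given component $u$.
\item[(H3)] For $u,s\in\ell^\infty(\Theta)$, define an affine map from scalar
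states to $Z_\Theta$ by
\[
 \Phi_{u,s}(a,p,P):=\big(a,\;u+p(s-u),\;ua+(s-u)P\big).
\]
Its linear part preserves time directions and space directions. Hence
$\Phi_{u,s}(E^\lc)\subset\Phi_{u,s}(E)^\lc$. Moreover
$\Phi_{u,s}[a;p,q]=[a;\,u+p(s-u),\,u+q(s-u)]$.
\end{itemize}

All states in the next three lemmas are scalar. The first lemma says that the
matrix of a pure state can be changed at will, at almost no cost to its labels.

\begin{lemma}\label{lem:move}
Let $a,b\in\S^+$, $p,q\in\R$ and $\eps>0$. Then $[a;p,q]$ lies in the hull of a
finite set consisting of one state $[b;p',q']$, with $|p'-p|\le\eps$ and
$|q'-q|\le\eps$, and of exact states whose label is $p$ or $q'$.
\end{lemma}

\begin{proof}
Choose $\kappa>1$ with $\kappa a-b\in\S^+$, and write
$\kappa a=b+\sum_{j=1}^d\omega_j\otimes\omega_j$ with $\omega_j\in\R^d$. Let
$\eta\in(0,1)$ and $w:=(1-\eta)/(\kappa-\eta)$, so that
$w\kappa+(1-w)\eta=1$. Then
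\[
 [a;p,q]=w\,[\kappa a;p,q']+(1-w)\,[\eta a;p,p],\qquad q':=p+\frac{q-p}{w\kappa}.
\]
This is a splitting along a time direction. Next, for $c\in\S^+$,
$\omega\in\R^d$ and $r\in\R$,
\[
 [c+\omega\otimes\omega;\,r,q']
 =(1-\eta)\Big[c;\,\frac{r-\eta q'}{1-\eta},\,q'\Big]
 +\eta\,\big[c+\eta^{-1}\omega\otimes\omega;\,q',q'\big].
\]
The two states on the right differ, in their first and third components, by
multiples of $\omega\otimes\omega$. As $d\ge2$, there is a unit vector
$\xi\perp\omega$, so this is a space direction. Starting from
$[\kappa a;p,q']$, use this splitting $d$ times to remove the terms
$\omega_j\otimes\omega_j$. We arrive at a state $[b;p',q']$. As $\eta\to0$ we
have $w\kappa\to1$, hence $q'\to q$ and $p'\to p$.
\end{proof}

The second lemma halves the gap between the labels.

\begin{lemma}\label{lem:half}
For every $\eps>0$, the state $[I;0,1]$ lies in the hull of finitely many pure
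states, each with a pair of labels within $\eps$ of $(0,\frac12)$, of
$(\frac12,1)$ or of $(\frac12,\frac12)$.
\end{lemma}

\begin{proof}
Let $P_1$ be the orthogonal projection on the first coordinate axis, and
$P_2:=I-P_1$. For $\alpha_1,\alpha_2>0$, write
\[
 (\alpha_1,\alpha_2\,|\,r_0,r_1,r_2)
 :=\big(\alpha_1P_1+\alpha_2P_2,\;r_0,\;r_1\alpha_1P_1+r_2\alpha_2P_2\big).
\]
If $r_1=r_2$, this state is pure, with labels $(r_0,r_1)$. Let $\eta\in(0,1)$.

\emph{Step 1: splitting in time.} With $r:=\frac12+\frac1{2-\eta}$,
\[
 [I;0,1]=(1,1\,|\,0,1,1)
 =\tfrac12\,(2-\eta,\eta\,|\,0,r,\tfrac12)+\tfrac12\,(\eta,2-\eta\,|\,0,\tfrac12,r).
\]
We treat the first state on the right. The second is treated in the same way,
with $P_1$ and $P_2$ exchanged.

\emph{Step 2: splitting in space.} With $M:=(2-2\eta+\eta^2)/\eta$,
$p:=-\frac{\eta}{2(1-\eta)}$ and $r':=\frac12+\frac1{\eta M}$,
\[
 (2-\eta,\eta\,|\,0,r,\tfrac12)
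 =(1-\eta)\,(\eta,\eta\,|\,p,\tfrac12,\tfrac12)+\eta\,(M,\eta\,|\,\tfrac12,r',\tfrac12).
\]
Indeed $(1-\eta)\eta+\eta M=2-\eta$, $(1-\eta)p+\frac\eta2=0$, and
$\eta M(r'-\frac12)=1=(2-\eta)(r-\frac12)$. The two states on the right differ,
in their first and third components, by multiples of $P_1$. This is a space
direction, with $\xi$ in the range of $P_2$. The first of the two is pure, with
labels $(p,\frac12)$.

\emph{Step 3: splitting in time again.} Let $(q_1,q_2)$ be the solution of
$(2-\eta)q_1+\eta q_2=2r'$ and $\eta q_1+(2-\eta)q_2=1$. Then
\[
 (M,\eta\,|\,\tfrac12,r',\tfrac12)
 =\tfrac12\,\big((2-\eta)M,\eta^2\,|\,\tfrac12,q_1,q_1\big)
 +\tfrac12\,\big(\eta M,(2-\eta)\eta\,|\,\tfrac12,q_2,q_2\big),
\]
and both states on the right are pure.

As $\eta\to0$ we have $p\to0$ and $r'\to1$, hence $q_1\to1$ and
$q_2\to\frac12$.
\end{proof}

Together, the two lemmas form a cycle that can be repeated with a fixed finite
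set of matrices.

\begin{lemma}\label{lem:cycle}
For $b\in\S^+$ and $\eps>0$ there is a finite set $F(b,\eps)\subset\S^+$ such
that, for every $\delta>0$,
\[
 [b;0,1]\in\big\{[c;p,q]:\ c\in F(b,\eps),\ \ p,q\in[-\eps,1+\eps],\ \
 |p-q|\le\delta\big\}^\lc .
\]
\end{lemma}

\begin{proof}
Put $\eps':=\min(\eps/7,1/12)$. Apply Lemma \ref{lem:half}, and then Lemma
\ref{lem:move} with target matrix $I$ to each resulting state, both with
accuracy $\eps'/2$. We obtain a finite set $E$ with $[I;0,1]\in E^\lc$. All
labels in $E$ lie in $[-\eps',1+\eps']$. Each element of $E$ is exact, or has
the form $[I;p,q]$ with $|p-q|\le\frac12+2\eps'\le\frac23$.

By (H3), any state $[I;p,q]$ lies in the hull of $\Phi_{p,q}(E)$. This set has
the same matrices as $E$. Its labels are within $\eps'|p-q|$ of the interval
between $p$ and $q$. Its non--exact elements have matrix $I$ and gap at most
$\frac23|p-q|$.

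Now use Lemma \ref{lem:move}, with accuracy $\eps'$, to split $[b;0,1]$ into
exact states and one state $[I;p,q]$. All labels lie in $[-\eps',1+\eps']$, so
$|p-q|\le2$. Apply the previous paragraph to every non--exact state, $k$ times
in succession. The gaps are then at most $2(\frac23)^k$. The distance of any
label from $[0,1]$ is at most $\eps'+2\eps'\sum_{j\ge0}(\frac23)^j=7\eps'$. The
matrices belong to a finite set that does not depend on $k$.
\end{proof}

\subsection{The set of relaxed states}

\begin{lemma}\label{lem:G}
For $K\ge1$ there are $\Lambda=\Lambda(d,K)\ge K$ and $\bar b\in\S^+$ such
that, for every $\Theta$, some open and lamination convex set
$\Gc\subset Z_\Theta$ has the following properties.

$(i)$ If $(a,u,U)\in\Gc$, then $a\in\S_\Lambda$,
$u^\theta\in[\Lambda^{-1},\Lambda]$ and $U^\theta\in\S_{\Lambda^2}$ for all
$\theta$.

$(ii)$ If $U^\theta\in\S_K$ for all $\theta$, then $(\bar b,1,U)\in\Gc$.

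$(iii)$ For every $\delta>0$, $\Gc=\{z\in\Gc:e(z)<\delta\}^\lc$.
\end{lemma}

\begin{proof}
\emph{Step 1: the constants.} The compact set $\S_{2K}$ is covered by finitely
many simplices contained in the open set $\S^+$. Let $b_1,\dots,b_J$ be their
vertices, and $\bar b:=J^{-1}\sum_jb_j$. The $b_j$ span $\S$. Choose
$\sigma\in(0,1)$ so small that $(A-\sigma\bar b)/(1-\sigma)\in\S_{2K}$ for all
$A\in\S_K$. This matrix is a convex combination of the $b_j$. Hence every
$A\in\S_K$ can be written as
\begin{equation}\label{eq:dec}
 A=\frac1J\sum_{j=1}^Js_jb_j\qquad\text{with }s_j\in[\sigma,J].
\end{equation}
Put $\eps:=\sigma/(2J)$. Choose $\Lambda>\max(K,2/\sigma,J+1)$ so that every
set $F(b_j,\eps)$ lies in the interior of $\S_\Lambda$.

\emph{Step 2: the set.} Define
\begin{gather*}
 \Oc:=\{u\in\ell^\infty(\Theta):\ \Lambda^{-1}<\inf u,\ \sup u<\Lambda\},\qquad
 \Kc:=\{[a;u,u]:\ a\in\mathrm{int}\,\S_\Lambda,\ u\in\Oc\},\\
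 \Gc:=\bigcap\big\{\Nc^\lc:\ \Nc\subset Z_\Theta\text{ open},\ \Nc\supset\Kc\big\}.
\end{gather*}
The set $\Gc$ is lamination convex and contains $\Kc$. The conditions in $(i)$
define a closed convex set containing $\Kc$. For each $\eta>0$, its open
$\eta$--neighbourhood is convex and therefore contains $\Gc$. This proves
$(i)$. We claim that, for each $j$,
\begin{equation}\label{eq:pureG}
 [b_j;u,s]\in\Gc\quad\text{if}\quad u+r(s-u)\in\Oc\ \text{ for all }r\in[-\eps,1+\eps].
\end{equation}
Indeed, the states $\Phi_{u,s}[c;r,r]$ with $c\in F(b_j,\eps)$ and
$r\in[-\eps,1+\eps]$ form a compact subset of $\Kc$. So any open
$\Nc\supset\Kc$ contains, for small $\delta$, the image under $\Phi_{u,s}$ of
the set in braces in Lemma \ref{lem:cycle}. By (H3),
$[b_j;u,s]=\Phi_{u,s}[b_j;0,1]\in\Nc^\lc$.

\emph{Step 3: proof of $(ii)$.} Apply \eqref{eq:dec} to each $U^\theta$. This
gives $s_j\in\ell^\infty(\Theta)$ with
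$(\bar b,1,U)=J^{-1}\sum_j[b_j;1,s_j]$. For $r\in[-\eps,1+\eps]$, the function
$1+r(s_j-1)$ takes its values in $[\sigma/2,J+1]$, so it lies in $\Oc$. Now use
\eqref{eq:pureG} and (H2).

\emph{Step 4: $\Gc$ is open.} We first show that $\Kc\subset\mathrm{int}\,\Gc$.
Let $z_0=[a_0;u_0,u_0]\in\Kc$. Fix $w\in(0,1)$ so small that
$(a_0-w\bar b)/(1-w)\in\mathrm{int}\,\S_\Lambda$. Fix linear forms $l_j$ on
$\S$ with $A=J^{-1}\sum_jl_j(A)b_j$ for all $A\in\S$. For $z=(a,u,U)$ close to
$z_0$,
\[
 z=(1-w)\Big[\frac{a-w\bar b}{1-w};\,u,u\Big]
 +\frac wJ\sum_{j=1}^J\big[b_j;\,u,\;u+w^{-1}l_j(U-ua)\big],
\]
where $l_j$ acts for each $\theta$ separately. If $z$ is close enough to $z_0$,
the first state lies in $\Kc$. The others lie in $\Gc$ by \eqref{eq:pureG},
because $\Oc$ is open and $U-ua$ is small. So $z\in\Gc$ by (H2).

We may now take $\Nc=\mathrm{int}\,\Gc$ in the definition of $\Gc$. This gives
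$\Gc\subset(\mathrm{int}\,\Gc)^\lc\subset\Gc$, and $\Gc$ is open by (H1).
Finally, $\{z\in\Gc:e(z)<\delta\}$ is an open set between $\Kc$ and $\Gc$, so
its hull is $\Gc$. This is $(iii)$.
\end{proof}

\subsection{Realization by fast switching}

Fix the data of Proposition \ref{prop:merge}, and take $\Lambda$, $\bar b$ and
$\Gc$ from Lemma \ref{lem:G}. A \emph{perturbation} is a continuous, compactly
supported map $w=(w_a,w_u,w_U):Q\to Z_\Theta$ such that
\begin{equation}\label{eq:pert}
 \int_Q\rho^\theta\big(w_u^\theta\,\Dc\psi+\tfrac12w_U^\theta:D^2\psi\big)=0,
 \qquad\theta\in\Theta,\ \psi\in C^\infty(\overline Q).
\end{equation}
A finite sum of perturbations is a perturbation. By a \emph{box} we mean an
open box in $Q$ whose spatial sides are shorter than $1$. We identify it with a
box in $\R^{1+d}$.

\begin{lemma}\label{lem:wave}
Let $\hat z=(\hat a,\hat u,\hat U)$ be a time direction and $\ell(t,x):=t$, or
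a space direction with vector $\xi$ and $\ell(t,x):=\xi\cdot x$. Let $h$ be
smooth and $1$--periodic with mean zero, and let $\chi$ be smooth with compact
support in a box. Then there are perturbations $w^\lambda$, supported in the
support of $\chi$, such that
\[
 \sup_Q\big\|w^\lambda-\chi\,h(\lambda\ell)\,\hat z\big\|\longrightarrow0
 \qquad\text{as }\lambda\to\infty .
\]
\end{lemma}

\begin{proof}
Let $\Dc^*$ be the formal adjoint of $\Dc$, that is $-\partial_t$ or
$\frac12\partial_t^2$, and let $\kappa\in\{1,2\}$ be its order. We take
$w_a:=\chi h(\lambda\ell)\hat a$ and
$(w_u^\theta,w_U^\theta):=(q^\theta,N^\theta)/\rho^\theta$, where
$(q^\theta,N^\theta)$ is a smooth, compactly supported solution of
\begin{equation}\label{eq:adj}
 \Dc^*q^\theta+\tfrac12D^2:N^\theta=0 .
\end{equation}
Then \eqref{eq:pert} follows by integration by parts.

For a time direction, let $H$ be periodic with $\Dc^*H=h$, and put
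\[
 \phi^\theta:=\lambda^{-\kappa}\rho^\theta\chi\,H(\lambda t),\qquad
 q^\theta:=-\tfrac12\hat U^\theta:D^2\phi^\theta,\qquad
 N^\theta:=\hat U^\theta\,\Dc^*\phi^\theta .
\]
Equation \eqref{eq:adj} holds. Moreover
$\Dc^*\phi^\theta=\rho^\theta\chi h(\lambda t)+O(\lambda^{-1})$ and
$D^2\phi^\theta=O(\lambda^{-1})$.

For a space direction, let $H$ be periodic with $H''=h$. With
$\partial_\xi:=\xi\cdot D$, put
\begin{gather*}
 \phi^\theta:=\lambda^{-2}\rho^\theta\chi\,H(\lambda\xi\cdot x),\qquad
 q^\theta:=\hat u^\theta\,\partial_\xi^2\phi^\theta,\\
 N^\theta:=\hat U^\theta\,\partial_\xi^2\phi^\theta
 -\big(2\hat u^\theta\,\Dc^*\phi^\theta+\hat U^\theta:D^2\phi^\theta\big)\,\xi\otimes\xi .
\end{gather*}
Since $D^2:(f\,\xi\otimes\xi)=\partial_\xi^2f$, equation \eqref{eq:adj} holds
again. Here
$\partial_\xi^2\phi^\theta=\rho^\theta\chi h(\lambda\xi\cdot x)+O(\lambda^{-1})$
and $\Dc^*\phi^\theta=O(\lambda^{-2})$. Also
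$\hat U^\theta:D^2\phi^\theta=O(\lambda^{-1})$, because
$\xi\cdot\hat U^\theta\xi=0$.

The family $(\rho^\theta)$ is regular, and $\hat u,\hat U$ are bounded in
$\theta$. So all error terms, after division by $\rho^\theta$, are uniform in
$\theta$. For the same reason, $w^\lambda$ is Lipschitz with values in
$Z_\Theta$ for each fixed $\lambda$.
\end{proof}

Write $(\cdot,\cdot)$ for the scalar product of $L^2(Q;\S)$.

\begin{lemma}\label{lem:step}
Let $z:Q\to\Gc$ be continuous, let $\delta>0$, and let
$g_0,\dots,g_n\in L^2(Q;\S)$. There is a perturbation $w$ such that $z+w$ takes
its values in $\Gc$,
\[
 \big|\{e(z+w)\ge\delta\}\big|\le\delta,\qquad\text{and}\qquad
 |(w_a,g_j)|\le\delta\quad\text{for all }j .
\]
\end{lemma}

\begin{proof}
Put $\Nc_k:=\{z'\in\Gc:e(z')<\delta\}^{(k)}$. By (H1) and Lemma
\ref{lem:G}$(iii)$, these sets are open and increase to $\Gc$. So
$|\{z\notin\Nc_{k_0}\}|\le\delta/2$ for some $k_0\ge1$. It is enough to prove
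the following claim, and to apply it successively for $k=k_0-1,\dots,0$ with
$\eta=\delta/(2k_0)$.

\emph{For every continuous $z:Q\to\Gc$, $k\ge0$ and $\eta>0$, there is a
perturbation $w$ such that $z+w$ takes its values in $\Gc$,
$|(w_a,g_j)|\le\eta$ for all $j$, and
$|\{z+w\in\Nc_k\}|\ge|\{z\in\Nc_{k+1}\}|-\eta$.}

Let $y$ be a point of the open set $O:=\{z\in\Nc_{k+1}\}$. Then
$z(y)=\sigma z_++(1-\sigma)z_-$, where $\sigma\in[0,1]$, $z_\pm\in\Nc_k$, and
$\hat z:=z_+-z_-$ is a time or a space direction. The segment $[z_-,z_+]$ is a
compact subset of $\Gc$. Choose $r>0$ such that its $2r$--neighbourhood lies in
$\Gc$, and the balls of radius $2r$ around $z_\pm$ lie in $\Nc_k$. Choose a box
in $O$, containing $y$, on which $\|z-z(y)\|<r$.

Finitely many such boxes cover $O$ up to measure $\eta/2$. Remove from each box
the closures of the preceding ones. We obtain disjoint open sets that still
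cover $O$ up to measure $\eta/2$, and we work in each of them separately.

Let $B$ be one of these sets, with data $y,\sigma,\hat z,r$, and let $\eta'>0$.
Choose $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and
$|B\setminus\{\chi=1\}|\le\eta'$. By mollifying a step function, choose a
smooth $1$--periodic $h$ with mean zero and values in $[-\sigma,1-\sigma]$,
equal to $-\sigma$ or $1-\sigma$ outside a set of measure $\eta'$ in each
period. The point $z(y)+\chi h(\lambda\ell)\hat z$ always lies in $[z_-,z_+]$.
It equals $z_-$ or $z_+$ on the set
\[
 B_\lambda:=\{\chi=1\}\cap\big\{h(\lambda\ell)\in\{-\sigma,1-\sigma\}\big\}.
\]
Take $w^\lambda$ from Lemma \ref{lem:wave}. For large $\lambda$, the map
$z+w^\lambda$ is within $2r$ of $z(y)+\chi h(\lambda\ell)\hat z$ on $B$. So it
takes its values in $\Gc$ on $B$, and in $\Nc_k$ on $B_\lambda$.

For a bounded periodic function $f$, the functions $f(\lambda\ell)$ converge
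weakly$^*$ to the mean of $f$ as $\lambda\to\infty$. Hence
$\liminf_\lambda|B_\lambda|\ge(1-\eta')(|B|-\eta')$ and
$(w^\lambda_a,g_j)\to0$. Take $\eta'$ small, then $\lambda$ large, and add the
perturbations obtained in the different sets $B$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:merge}]
\emph{Step 1: iteration.} Put $z_0:=(\bar b,1,(A^\theta)_\theta)$. This map is
continuous by equicontinuity, and it takes its values in $\Gc$ by Lemma
\ref{lem:G}$(ii)$. By Lemma \ref{lem:step}, we can construct continuous maps
$z_n=(a_n,u_n,U_n):Q\to\Gc$ such that $z_{n+1}-z_n$ is a perturbation and
\begin{equation}\label{eq:iter}
 \big|\{e(z_{n+1})\ge2^{-n}\}\big|\le2^{-n},\qquad
 |(a_{n+1}-a_n,a_j)|\le2^{-n}\quad\text{for all }j\le n .
\end{equation}

\emph{Step 2: convergence of the coefficient.} For $n>j$, \eqref{eq:iter} gives
$|(a_n-a_j,a_j)|\le2^{1-j}$. Therefore
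\[
 0\le\|a_n-a_j\|_{L^2}^2\le\|a_n\|_{L^2}^2-\|a_j\|_{L^2}^2+2^{2-j}.
\]
The norms $\|a_n\|_{L^2}$ are bounded. The inequality shows that their lower
limit is at least their upper limit, so they converge. It then shows that
$(a_n)$ is a Cauchy sequence in $L^2$. Let $a$ be a Borel version of the limit
with values in $\S_\Lambda$. It does not depend on $\theta$.

\emph{Step 3: passage to the limit.} Fix $\theta$. By Lemma \ref{lem:G}$(i)$, a
subsequence of $u_n^\theta$ converges weakly$^*$ in $L^\infty(Q)$ to some
$u^\theta$ with values in $[\Lambda^{-1},\Lambda]$. The subsequence may depend
on $\theta$. The functions $U_n^\theta-u_n^\theta a$ are uniformly bounded, and
they tend to zero in measure by \eqref{eq:iter} and Step 2. Hence
$U_n^\theta\to u^\theta a$ weakly$^*$ along the subsequence. Since $z_n-z_0$ is
a perturbation,\[
 \int_Q\rho^\theta\big(u_n^\theta\,\Dc\psi+\tfrac12U_n^\theta:D^2\psi\big)
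 =\int_Q\rho^\theta\big(\Dc\psi+\tfrac12A^\theta:D^2\psi\big).
\]
As $\rho^\theta\in L^1(Q)$, we may pass to the limit, and we obtain
\eqref{eq:merge}.
\end{proof}

\appendix
\section{Superposition on the torus}

We use the following superposition principle
(\cite[Theorem 2.6]{Fi}, \cite[Theorem 2.5]{Tr}). Consider a diffusion operator
on $[0,\tau]\times\R^N$ with a bounded Borel drift and a bounded Borel
nonnegative definite diffusion matrix. Then every weakly continuous curve of
probability measures that solves its Fokker--Planck equation is the family of
marginals of a solution of its martingale problem on $C([0,\tau];\R^N)$.

\begin{lemma}\label{lem:sup}
Let $a$ be a $(\Lambda,\tau)$--coefficient, let $x\in\R^d$, and let $\nu$ solve
\eqref{eq:fp} with $\nu_0=\delta_{[x]}$. Then \eqref{eq:sde} has a weak
solution on $[0,\tau]$ such that $X_0=x$ and $[X_t]$ has law $\nu_t$ for all
$t$.
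\end{lemma}

\begin{proof}
Let $\iota:\T^d\to\R^{2d}$ be a smooth embedding. The image of $\nu$ under
$\iota$ solves the Fokker--Planck equation whose diffusion matrix and drift are
$D\iota\,a\,D\iota^\top$ and $\frac12a:D^2\iota$ on $\iota(\T^d)$, and zero
elsewhere. These coefficients are bounded and Borel. The superposition
principle gives a continuous process with these marginals, and it stays in the
closed set $\iota(\T^d)$.

Every $f\in C^\infty(\T^d)$ has the form $\tilde f\circ\iota$ with
$\tilde f\in C_c^\infty(\R^{2d})$. So the corresponding process on $\T^d$
solves the martingale problem of $\frac12a:D^2$ for periodic test functions.
Let $X$ be its continuous lift to $\R^d$ with $X_0=x$. On any ball of radius
$1/4$, a function in $C_c^\infty(\R^d)$ agrees with a smooth periodic function.
Localizing at the successive times at which $X$ has moved by $1/8$ shows that
$X$ solves the martingale problem on $\R^d$.
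\end{proof}

\end{document}
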